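\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks, linkcolor=red, citecolor=blue, urlcolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}
\title[Intermediate subalgebras for measure preserving actions]{Non-commutative factor theorem for measure preserving actions of linear and acylindrically hyperbolic groups}
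\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study when every von Neumann algebra between $L(\Gamma)$ and $L^\infty(X)\rtimes\Gamma$ comes from a factor of the probability measure preserving action $\Gamma\curvearrowright X$. Let $\Gamma$ be an infinite linear or acylindrically hyperbolic group, or a finite product of such groups. We show that this holds for all actions if and only if $\Gamma$ has no non-trivial finite or abelian normal subgroup. The action need not be free, ergodic, compact or mixing, and a tracial coefficient algebra is allowed. For an arbitrary infinite group, we show that it holds for the Bernoulli shift if and only if the group is ICC.
\end{abstract}
\maketitle

\section{Introduction}
A crossed product records a dynamical system, and a basic question is whether its subalgebras record the factors of that system. Let $\Gamma\curvearrowright(X,\mu)$ be a probability measure preserving (pmp) action of a countable group. Each equivariant factor map $X\to Y$ gives an intermediate von Neumann algebra
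\[
L(\Gamma)\subset L^\infty(Y)\rtimes\Gamma\subset L^\infty(X)\rtimes\Gamma .
\]
When there are no others, the action is said to have the \textbf{intermediate von Neumann algebra property} (IVAP). Which groups and actions have this property? This Galois-type problem has its roots in the work of Packer \cite{Pa85}, and it was recently posed in this form by Chifan and Flood \cite{CF26}.

Suzuki \cite{Su20} classified the intermediate algebras that already contain $L^\infty(Y)$ for an essentially free factor $Y$. Without such a factor, the known results need an action of a special kind. For ICC groups, the IVAP was proved for profinite actions by Jiang--Skalski \cite{JS21} and for compact ergodic actions by Chifan--Das \cite{CD20}. Certain non-faithful actions and certain algebraic actions were treated in \cite{Am21} and \cite{Ji21}. For non-inner amenable groups, Chifan--Flood \cite{CF26} obtained it for weakly compact actions and for free ergodic distal actions. To our knowledge, it was open even for the Bernoulli shift of a free group. On the non-singular side, intermediate algebras have been classified for the boundary action of a higher rank lattice by Boutonnet--Houdayer \cite{BH23}, and with tracial coefficients by Amrutam--Jiang--Zhou \cite{AJZ26}.

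We solve the problem for two large classes of groups, with no assumption on the action. Below, \emph{linear} means linear over some field.

\begin{thm}\label{thm:main}
Let $\Gamma$ be an infinite group which is a finite direct product of groups, each of which is linear or acylindrically hyperbolic. The following are equivalent.
\begin{itemize}
\item[(i)] $\Gamma$ has no non-trivial finite or abelian normal subgroup.
\item[(ii)] Every free ergodic pmp action of $\Gamma$ has the IVAP.
\item[(iii)] For every pmp action $\Gamma\curvearrowright(X,\mu)$ and every trace-preserving $\Gamma$-von Neumann algebra $(\cN,\tau)$, every von Neumann algebra $\cM$ with
\[
\cN\rtimes\Gamma\subset\cM\subset(L^\infty(X)\ovt\cN)\rtimes\Gamma
\]
is a crossed product $\cM_0\rtimes\Gamma$, where $\cN\subset\cM_0\subset L^\infty(X)\ovt\cN$.
\end{itemize}
If $\cN$ in {\rm(iii)} is a factor, then $\cM_0=L^\infty(Y)\ovt\cN$ for a factor $Y$ of the action.
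\end{thm}

Thus all pmp actions have the IVAP when $\Gamma$ is a non-abelian free group, an ICC hyperbolic group, $\mathrm{PSL}_n(\Z)$, or a product of such groups. For Bernoulli shifts we can treat every group.

\begin{thm}\label{thm:bernoulli}
Let $\Gamma$ be an infinite group, let $\cD_0\neq\C$ be a tracial von Neumann algebra, and let $\Gamma$ act on $\cD=\overline{\bigotimes}_\Gamma\cD_0$ by the shift. Every von Neumann algebra between $L(\Gamma)$ and $\cD\rtimes\Gamma$ is the crossed product of an invariant subalgebra of $\cD$ if and only if $\Gamma$ is ICC. If $\Gamma$ is ICC, every pmp action of $\Gamma$ that is mixing of order four also has the IVAP.
\end{thm}

Some hypothesis on the group or the action is needed beyond non-inner amenability. The non-inner amenable group $(\Z/2\Z)\wr F_2$ has a free ergodic action without the IVAP (Example~\ref{ex:wreath}), so weak compactness cannot simply be removed from the theorem of Chifan--Flood. We do not characterize, among all countable groups, those whose pmp actions all have the IVAP.

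Our coefficient setting and final splitting step are taken from \cite{AJZ26}, which builds on \cite{BH23} and \cite{Su20}. There, one conjugates elements of $\cM$ by group elements tending to infinity. This pushes the non-trivial Fourier modes away and locates a piece of the coefficient algebra inside $\cM$. One deduces that $\cM$ is a crossed product, and then splits $\cM_0$ using the theorem of Ge--Kadison \cite{GK96}. On a boundary, contraction ensures that the surviving piece is not scalar. For an ergodic pmp action, the average of the conjugates of a single element is just its trace. We therefore work with products of four conjugates. The proof of Theorem~\ref{thm:main} has three ingredients.

First, we determine when a product of four generic conjugates of group elements is trivial. This can be done for a class of groups that we call \emph{verbally semisimple} (Definition~\ref{def:vs}). It contains the groups satisfying (i) above. It also contains all mixed-identity-free groups in the sense of Hull--Osin \cite{HO16}, including the exotic building lattices of \cite{LLV26}.

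Second, we use this to compute fourth moments of generic conjugates in an ultrapower. The computation is in the spirit of Popa's free independent sequences \cite{Po95}, except that the coefficients of degree $e$ commute instead of becoming free.

Finally, if $\cM$ is not a crossed product, we find a non-zero self-adjoint Fourier coefficient $a$ whose correlations vanish on average. This is proved by an induction of van der Corput type, reminiscent of \cite{Be87}. Its last step says that the translates of $a^2$ average to zero, which is absurd. The outcome is the following more general statement.

\begin{thm}\label{thm:general}
Assertion {\rm(iii)} of Theorem~\ref{thm:main} holds for every verbally semisimple group.
\end{thm}

Since ergodicity is not required, we can apply this to the graph of a homomorphism. The result is a measure preserving counterpart of a theorem of Houdayer--Ioana \cite{HI25} on automorphisms that fix $L(\Gamma)$ pointwise.

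\begin{corollary}\label{cor:hom}
Let $X$ and $Y$ be pmp actions of a verbally semisimple group $\Gamma$. Every normal $*$-homomorphism $\theta:L^\infty(Y)\rtimes\Gamma\to L^\infty(X)\rtimes\Gamma$ that is the identity on $L(\Gamma)$ maps $L^\infty(Y)$ into $L^\infty(X)$.
\end{corollary}

\subsection*{Conventions}
Acting groups are countable. Von Neumann algebras other than ultrapowers have separable preduals. For a trace-preserving action $\sigma:\Gamma\curvearrowright(\cB,\tau)$, we denote the canonical unitaries of $\cB\rtimes\Gamma$ by $u_t$. We write
\[
x^t=u_txu_t^*\quad\text{for operators},\qquad h^t=tht^{-1}\quad\text{for group elements}.
\]
The trace-preserving conditional expectation onto a subalgebra $\cM$ is $\E_\cM$, and $\E=\E_\cB$. An element of $\cB u_h$ is a \textbf{monomial of degree $h$}. The component of degree $h$ of $x$ is $x_{[h]}=\E(xu_h^*)u_h$, so that $x=\sum_hx_{[h]}$ in $\|\cdot\|_2$.

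If $L(\Gamma)\subset\cM$ and $\E_\cM(\cB)\subset\cB$, then $\cM=(\cM\cap\cB)\rtimes\Gamma$, because $\E_\cM(bu_h)=\E_\cM(b)u_h$. Conversely, every $\cM$ of the form $\cM_0\rtimes\Gamma$ satisfies $\E(\cM)\subset\cM$.

\section{Proof of main results}
\subsection{Generic conjugates}
Let $H=H_1\times\dots\times H_d$ be a finite product of non-abelian simple groups. Its center is trivial, so we identify $H$ with the group of inner automorphisms in $\Aut(H)$. Every automorphism permutes the factors $H_i$. We define the \textbf{support} of $h\in\Aut(H)$ by
\[
\supp h=\{i\mid h|_{H_i}\neq\mathrm{id}\}.
\]
Only $e$ has empty support, and $\supp h^{-1}=\supp h^x=\supp h$ for $x\in H$. If $h$ and $k$ have disjoint supports, then they commute and $\supp hk=\supp h\cup\supp k$.

\begin{lemma}\label{lem:words}
Let $h,h',k,k',l,h_1,\dots,h_4\in\Aut(H)$.
\begin{itemize}
\item[(i)] If $h^x\,k\,(h')^x\,k'=e$ for all $x\in H$, then $h'=h^{-1}$, $k'=k^{-1}$, and the supports of $h$ and $k$ are disjoint.
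\item[(ii)] If $h_1^x\,h_2^y\,h_3^{lx}\,h_4^{ly}=e$ for all $x,y\in H$, then $h_3=h_1^{-1}$, $h_4=h_2^{-1}$, and the supports of $h_1$, $h_2$ and $l$ are pairwise disjoint.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $H(k)\leq H$ be generated by the elements $k^sk^{-1}=s\,k(s)^{-1}$, $s\in H$. It is normal in $H$, since $(k^sk^{-1})^x=(k^{xs}k^{-1})(k^xk^{-1})^{-1}$. If $i\in\supp k$, choose $s\in H_i$ with $k(s)\neq s$. The $i$-th coordinate of $s\,k(s)^{-1}$ is non-trivial, whether or not $k$ preserves $H_i$. Hence $H_i\subset H(k)$.

In the given identity, replace $x$ by $s^{-1}x$ and conjugate by $s\in H$. We get $h^xk^s(h')^x(k')^s=e$. Comparing with the case $x=e$ gives $h^xk^s(h')^x=hk^sh'$, that is,
\[
(k^s)^{-1}\,(h^{-1}h^x)\,k^s=h'\,\big((h')^x\big)^{-1}.
\]
The right side does not depend on $s$, so $h^{-1}h^x$ commutes with $k^sk^{-1}$ for all $x,s\in H$. Thus $H(h^{-1})$ commutes with $H(k)$. Since each $H_i$ is non-abelian, the supports of $h$ and $k$ are disjoint. Now $h^x$ commutes with $k$, and the identity becomes $k(hh')^xk'=e$. So $hh'$ centralizes $H$. This gives $hh'=e$, and then $kk'=e$.

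(ii) The identity can be written as
\[
h_1^x\,(h_2^yl)\,h_3^x\,(h_4^yl^{-1})=e.
\]
Applying (i) for each fixed $y$, we obtain $h_3=h_1^{-1}$, $\supp h_1\cap\supp(h_2^yl)=\emptyset$, and $h_2^y\,l\,h_4^y\,l^{-1}=e$. Applying (i) to the last identity gives $h_4=h_2^{-1}$ and $\supp h_2\cap\supp l=\emptyset$. Therefore $\supp(h_2^yl)=\supp h_2\cup\supp l$, and the claim follows.
\end{proof}

Let $\Gamma\leq\Aut(H)$ be countable. Consider the maps $H^\N\to\Aut(H)$ under pointwise multiplication. Let $\cW$ be the subgroup generated by the constant maps with values in $\Gamma$ and by the coordinate maps, which we call \textbf{variables}. So $\cW$ is a countable group containing $\Gamma$, and each of its elements depends on finitely many variables. The support of $t\in\cW$ is the union of the supports of its values. Elements of $\cW$ with disjoint supports commute, and the support of their product is the union of their supports.

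\begin{definition}\label{def:vs}
A group $\Gamma$ is \textbf{verbally semisimple} if it has an embedding $\Gamma\leq\Aut(H)$, with $H$ as above, with the following property. For all $t_1,\dots,t_r\in\cW\setminus\{e\}$, there is $p\in(\Gamma\cap H)^\N$ such that $t_j(p)\neq e$ for every $j$.
\end{definition}

Recall that $\Gamma$ is \textbf{mixed-identity-free} (MIF) if, for every $n$, no non-trivial element of $\Gamma*F_n$ vanishes identically on $\Gamma^n$. Hull and Osin \cite{HO16} proved that an acylindrically hyperbolic group without non-trivial finite normal subgroups is MIF.

\begin{proposition}\label{prop:examples}
The following groups are verbally semisimple:
\begin{itemize}
\item[(i)] MIF groups;
\item[(ii)] linear groups with no non-trivial finite or abelian normal subgroup;
\item[(iii)] finite direct products of verbally semisimple groups.
\end{itemize}
\end{proposition}
\begin{proof}
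(i) Embed $\Gamma$ in any non-abelian simple group $H$. The maps $t_1,\dots,t_r$ are represented by non-trivial elements of $\Gamma*F_n$ for some $n\geq2$. Two non-trivial normal subgroups of this free product cannot commute, so they intersect non-trivially. Hence the normal closures of our $r$ elements have a common element $w\neq e$. At a point of $\Gamma^n$ where $w$ does not vanish, none of the $t_j$ vanishes.

(ii) Let $\mathbf G$ be the Zariski closure of $\Gamma$ over an algebraically closed field, identified with its group of points, and let $\mathbf G^0$ be its identity component. Let $R$ be the preimage in $\mathbf G^0$ of the center of $\mathbf G^0/\mathrm{Rad}(\mathbf G^0)$. It is closed, solvable and normal in $\mathbf G$. The group $H=\mathbf G^0/R$ is a finite product of non-abelian simple groups \cite[\S27.5, \S29.5]{Hu75}.

Conjugation gives a homomorphism $\mathbf G\to\Aut(H)$ which maps $\mathbf G^0$ onto $H$. Its kernel $Z$ is closed, and $Z\cap\mathbf G^0=R$. The solvable normal subgroup $\Gamma\cap R$ of $\Gamma$ is trivial, since otherwise the last non-trivial term of its derived series would be an abelian normal subgroup of $\Gamma$. Hence $\Gamma\cap Z$ is finite, and therefore trivial. Thus $\Gamma\leq\Aut(H)$.

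A word representing $t_j$ defines a morphism $(\mathbf G^0)^n\to\mathbf G$. The preimage of $Z$ is closed, and it is proper because $t_j\neq e$. The variety $(\mathbf G^0)^n$ is irreducible and $(\Gamma\cap\mathbf G^0)^n$ is dense in it. So some point of $(\Gamma\cap\mathbf G^0)^n$ avoids all $r$ preimages.

(iii) Given $\Gamma\leq\Aut(H)$ and $\Gamma'\leq\Aut(H')$, use $\Gamma\times\Gamma'\leq\Aut(H\times H')$. A word map for the product is a pair of word maps, one for each factor. If it is non-trivial, so is one of its two components. Choose the two coordinates of $p$ separately, so that no non-trivial component vanishes.
\end{proof}

\subsection{Fourth moments in the ultrapower}\label{sub:moments}
In this subsection and the next, $\Gamma\leq\Aut(H)$ is as in Definition~\ref{def:vs}, and $\Gamma\curvearrowright(\cB,\tau)$ is a trace-preserving action.

Since $\cW$ is countable, there are points $p_\nu\in(\Gamma\cap H)^\N$, $\nu\in\N$, such that each $t\in\cW\setminus\{e\}$ satisfies $t(p_\nu)\neq e$ for all large $\nu$. Note that $t(p_\nu)\in\Gamma$. Fix a free ultrafilter $\omega$ on $\N$ and put
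\[
u_t=(u_{t(p_\nu)})_\nu\in L(\Gamma)^\omega\subset(\cB\rtimes\Gamma)^\omega,\qquad t\in\cW.
\]
This extends the unitary representation of $\Gamma$ to $\cW$, and we keep the notation $x^t=u_txu_t^*$. The unitaries $u_t$ normalize $\cB^\omega$, and
\begin{equation}\label{eq:orth}
\tau(bu_t)=0\qquad\text{for } b\in\cB^\omega,\ t\in\cW\setminus\{e\}.
\end{equation}
If $a$ is central in $\cB$, then $a^t$ is central in $\cB^\omega$. If $L(\Gamma)\subset\cM\subset\cB\rtimes\Gamma$, then
\begin{equation}\label{eq:EM}
\E_{\cM^\omega}(x^t)=\E_\cM(x)^t\qquad\text{for } x\in\cB\rtimes\Gamma,\ t\in\cW.
\end{equation}

For $I\subset\{1,\dots,d\}$, let $\Gamma_I$ be the subgroup of elements of $\Gamma$ whose support is disjoint from $I$. Let $\E_I$ be the conditional expectation onto $\cB\rtimes\Gamma_I$.

Fix $l\in\cW$ and two distinct variables $g,g'$ on which $l$ does not depend. For $x_1,\dots,x_4\in\cB\rtimes\Gamma$, set
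\[
\Phi(x_1,x_2,x_3,x_4)=\tau\big(x_1^{g}\;x_2^{g'}\;x_3^{lg}\;x_4^{lg'}\big).
\]
Since $\tau$ is a trace, for each $i$ we have
\begin{equation}\label{eq:holder}
|\Phi(x_1,x_2,x_3,x_4)|\leq\|x_i\|_2\prod_{j\neq i}\|x_j\|.
\end{equation}

\begin{lemma}\label{lem:moments}
Write $\Phi=\Phi(x_1,x_2,x_3,x_4)$.
\begin{itemize}
\item[(i)] Suppose that $x_1$ is a monomial of degree $h$. Then $\Phi=0$ unless $\supp h\cap\supp l=\emptyset$, and $\Phi=\Phi(x_1,x_2,(x_3)_{[h^{-1}]},x_4)$.
\item[(ii)] Suppose that $x_2$ is a monomial of degree $k$, and let $I=\supp k$. Then $\Phi=0$ unless $I\cap\supp l=\emptyset$, and
\[
\Phi=\Phi\big(\E_I(x_1),x_2,\E_I(x_3),(x_4)_{[k^{-1}]}\big).
\]
\item[(iii)] Suppose that $x_4\in\cB$. Then $\Phi=\Phi(x_1,\E(x_2),x_3,x_4)$.
\end{itemize}
\end{lemma}
\begin{proof}
The maps $\E$, $\E_I$ and $x\mapsto x_{[h]}$ are contractive for $\|\cdot\|$ and for $\|\cdot\|_2$. By Kaplansky's density theorem, \eqref{eq:holder} and linearity, we may assume that each $x_i$ is a monomial, say of degree $h_i$. Then
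\[
x_1^{g}x_2^{g'}x_3^{lg}x_4^{lg'}\in\cB^\omega u_t,\qquad t=h_1^{g}h_2^{g'}h_3^{lg}h_4^{lg'}.
\]
By \eqref{eq:orth}, $\Phi=0$ unless $t=e$ in $\cW$. If $t=e$, we can apply Lemma~\ref{lem:words}(ii) to every value of $l$, because $l$ does not depend on $g$ or $g'$. So $\Phi=0$ unless $h_3=h_1^{-1}$, $h_4=h_2^{-1}$, and the supports of $h_1$, $h_2$ and $l$ are pairwise disjoint. All three assertions follow.
\end{proof}

\subsection{Intermediate subalgebras are crossed products}
We now take $\cB=L^\infty(X)\ovt\cN$ and an intermediate von Neumann algebra $\cN\rtimes\Gamma\subset\cM\subset\cB\rtimes\Gamma$. Note that
\[
\cN'\cap\cB=L^\infty(X)\ovt Z(\cN)=Z(\cB).
\]
We first produce a test element from the failure of the conclusion.

\begin{lemma}\label{lem:test}
Suppose that $\E_\cM(\cB)\not\subset\cB$. Then there are $k\in\Gamma\setminus\{e\}$ and a monomial $v_+$ of degree $k$, with $\|v_+\|\leq1/2$, having the following properties. Put
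\[
v_-=v_+^*,\qquad v=v_++v_-,\qquad x=\E_\cM(v),\qquad a=\E(x),\qquad I=\supp k.
\]
Then $a$ is a non-zero central element of $\cB$, and $\E_I(x)=a$.
\end{lemma}
\begin{proof}
Let $S$ be the set of $h\in\Gamma$ such that $\E_\cM(b)_{[h]}\neq0$ for some $b\in\cB$. By assumption, $S\neq\{e\}$. Choose $k\in S\setminus\{e\}$ whose support $I$ is maximal for inclusion. The map $b\mapsto\E_\cM(b)_{[k]}$ is normal and $\cN$-bimodular. Hence there is $b\in L^\infty(X)$ with $v_+:=\E_\cM(b)_{[k]}\neq0$, and this $v_+$ commutes with $\cN$.

It follows that $\E(\E_\cM(v_+))$ commutes with $\cN$, so it is central in $\cB$. It is non-zero, because
\[
\tau\big(b^*\,\E(\E_\cM(v_+))\big)=\tau\big(\E_\cM(b)^*\,v_+\big)=\|v_+\|_2^2>0.
\]
After multiplying $b$ by a suitable scalar, we may assume that its real part is non-zero and that $\|v_+\|\leq1/2$. Then $a$ is non-zero and central.

We have $\E_\cM(v_+)\in\E_\cM(\cB)u_k$. So if its component of degree $h$ is non-zero, then $hk^{-1}\in S$. If moreover $h\in\Gamma_I$, then $\supp(hk^{-1})$ is the disjoint union of $\supp h$ and $I$, and maximality forces $h=e$. Thus $\E_I(\E_\cM(v_+))=\E(\E_\cM(v_+))$. Adding the adjoint of this equality gives $\E_I(x)=a$.
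\end{proof}

Keep this notation. The elements $v$, $x$ and $a$ are self-adjoint contractions. For $l\in\cW$ and a variable $g$, define the \textbf{correlation}
\[
c(l,g)=a^{g}\,a^{lg}.
\]
It is a self-adjoint contraction in the center of $\cB^\omega$. For $n\geq1$ and $r\geq0$, put
\[
\delta_n(r)=\sup\Big\|\frac1n\sum_{i=1}^nc(l,g_i)\Big\|_2.
\]
The supremum is over all $l\in\cW$ with $|\supp l|\geq r$ and all distinct variables $g_1,\dots,g_n$ on which $l$ does not depend. The supremum over the empty set is $0$, so $\delta_n(d+1)=0$.

\begin{proposition}\label{prop:vanish}
For every $0\leq r\leq d$, we have $\lim_n\delta_n(r)=0$.
\end{proposition}
\begin{proof}
Fix $\epsilon>0$ and a finite set $F\subset\Gamma$ containing $e$ such that
\[
\Big\|x-\sum_{h\in F}x_{[h]}\Big\|_2\leq\epsilon.
\]
Let $l$, $g$, $g'$ and $\Phi$ be as in Subsection~\ref{sub:moments}. We compute $\Phi(x,a,x,a)$ in two ways.

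\smallskip
\noindent\emph{Step 1: expanding $x$.}
By \eqref{eq:holder} and Lemma~\ref{lem:moments}(i), the number $\Phi(x,a,x,a)$ is within $\epsilon$ of
\[
\sum_{h\in F\cap\Gamma_{\supp l}}\Phi\big(x_{[h]},a,x_{[h]}^*,a\big).
\]
Here we used $x_{[h^{-1}]}=x_{[h]}^*$. Take $h$ in this sum and write $x_{[h]}=bu_h$, where $\|b\|\leq1$. Put $s=h^g$. Since $l$ commutes with $s$, we also have $h^{lg}=s$. As $a$ is central,
\begin{align*}
\Phi\big(x_{[h]},a,x_{[h]}^*,a\big)
&=\tau\big(b^g\,u_s\,a^{g'}\,u_s^*\,(b^*)^{lg}\,a^{lg'}\big)\\
&=\tau\big(b^g(b^*)^{lg}\;a^{sg'}a^{lg'}\big)
=\tau\big(f_h(g)\;c(s^{-1}l,g')\big),
\end{align*}
where $f_h(g)=\big(b^g(b^*)^{lg}\big)^{s^{-1}}$. This is a contraction that does not involve $g'$. For $h=e$ we have $b=a$, and the term is $\tau(c(l,g)c(l,g'))$.

\smallskip
\noindent\emph{Step 2: moving the conditional expectation.}
Put $y=\E_\cM(a)$. We claim that
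\[
\Phi(x,a,x,a)=\Phi(x,x,x,a)=\Phi(x,x,x,y)=\Phi(x,v,x,y).
\]
The first equality is Lemma~\ref{lem:moments}(iii). For the other two, observe that when three of the four factors in the definition of $\Phi$ lie in $\cM^\omega$, applying $\E_{\cM^\omega}$ to the remaining one does not change the trace. By \eqref{eq:EM}, this replaces $a$ by $y$, and $v$ by $x$.

Let $k_\pm=k^{\pm1}$. If $I$ meets $\supp l$, then $\Phi(x,v_\pm,x,y)=0$ by Lemma~\ref{lem:moments}(ii). Otherwise, the same lemma and the equality $\E_I(x)=a$ give
\[
\Phi(x,v_\pm,x,y)=\Phi\big(a,v_\pm,a,y_{[k_\mp]}\big).
\]
Write $v_\pm=bu_{k_\pm}$ and $y_{[k_\mp]}=u_{k_\pm}^*b'$, with $b,b'$ contractions in $\cB$. Put $s=k_\pm^{g'}$, which commutes with $l$. Then
\[
\Phi(x,v_\pm,x,y)=\tau\big(a^g\,b^{g'}\,u_s\,a^{lg}\,u_s^*\,(b')^{lg'}\big)=\tau\big(f_\pm(g')\;c(sl,g)\big),
\]
where $f_\pm(g')=b^{g'}(b')^{lg'}$. This is a contraction that does not involve $g$.

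\smallskip
\noindent\emph{Step 3: averaging.}
Comparing the two computations, we find that $\tau(c(l,g)c(l,g'))$ is within $\epsilon$ of
\begin{equation}\label{eq:recursion}
\sum_{\pm}\tau\Big(f_\pm(g')\;c\big(k_\pm^{g'}l,\,g\big)\Big)
-\sum_{\substack{h\in F\cap\Gamma_{\supp l}\\ h\neq e}}\tau\Big(f_h(g)\;c\big((h^{-1})^{g}\,l,\,g'\big)\Big),
\end{equation}
where the first sum is omitted if $I$ meets $\supp l$. There are at most $|F|+1$ terms. In each of them, $l$ has been multiplied by a non-trivial element whose support is disjoint from $\supp l$. So the support has strictly increased.

Now suppose that $|\supp l|\geq r$, and let $g_1,\dots,g_n$ be distinct variables on which $l$ does not depend, with $n\geq2$. We have
\[
\Big\|\frac1n\sum_{i=1}^nc(l,g_i)\Big\|_2^2\leq\frac1n+\frac1{n^2}\Big|\sum_{i\neq j}\tau\big(c(l,g_i)c(l,g_j)\big)\Big|.
\]
Insert \eqref{eq:recursion} with $(g,g')=(g_i,g_j)$. For a term of the first sum, fix $j$ and sum over $i\neq j$. The element $k_\pm^{g_j}l$ does not depend on these $n-1$ variables, so
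\[
\Big|\tau\Big(f_\pm(g_j)\sum_{i\neq j}c\big(k_\pm^{g_j}l,\,g_i\big)\Big)\Big|\leq(n-1)\,\delta_{n-1}(r+1).
\]
For a term of the second sum, fix $i$ and sum over $j\neq i$ to get the same bound. The set $F$ does not depend on $l$ or on the variables. Taking the supremum therefore yields
\[
\delta_n(r)^2\leq\frac1n+\epsilon+(|F|+1)\,\delta_{n-1}(r+1).
\]
Since $\epsilon$ was arbitrary, $\lim_n\delta_n(r+1)=0$ implies $\lim_n\delta_n(r)=0$. We conclude by downward induction from $\delta_n(d+1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose that $\E_\cM(\cB)\not\subset\cB$, and take $a$ from Lemma~\ref{lem:test}. For $l=e$ we have $c(e,g)=(a^2)^g$. Hence, for every $n$,
\[
\delta_n(0)\geq\Big\|\frac1n\sum_{i=1}^n(a^2)^{g_i}\Big\|_2\geq\tau(a^2)>0.
\]
This contradicts Proposition~\ref{prop:vanish}. So $\E_\cM(\cB)\subset\cB$, and $\cM=(\cM\cap\cB)\rtimes\Gamma$.
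\end{proof}

\subsection{Mixing actions of ICC groups}
For a general ICC group we have no control over products of four conjugates, and mixing takes its place. Call a trace-preserving action $\Gamma\curvearrowright(\cD,\tau)$ \textbf{clustering} if, for all $b_1,\dots,b_4\in\cD$ of trace zero,
\begin{align}
\tau\big(b_1^r\,b_2^s\,b_3^t\,b_4\big)&\to0&&\text{as } r,s,t\to\infty,\label{eq:cl1}\\
\tau\big(b_1^t\,b_2\,b_3^t\,b_4\big)&\to\tau(b_1b_3)\,\tau(b_2b_4)&&\text{as } t\to\infty.\label{eq:cl2}
\end{align}
Bernoulli shifts, commutative or not, are clustering. Indeed, it suffices to check this on finitely supported tensors, where the traces eventually factor.

A pmp action is \textbf{mixing of order four} if $\tau(\prod_{i=1}^4b_i^{t_i})\to\prod_{i=1}^4\tau(b_i)$ for all $b_i\in L^\infty(X)$ whenever $t_i^{-1}t_j\to\infty$ for all $i\neq j$. Such an action is mixing of orders two and three as well, and \eqref{eq:cl2} follows. For \eqref{eq:cl1}, pass to a subsequence along which each of $r^{-1}s$, $r^{-1}t$ and $s^{-1}t$ is constant or tends to infinity. Then merge the functions whose relative position is constant and apply mixing. So these actions are also clustering.

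\begin{proposition}\label{prop:mixing}
Let $\Gamma$ be an infinite ICC group and let $\Gamma\curvearrowright(\cD,\tau)$ be clustering. Then every von Neumann algebra $L(\Gamma)\subset\cM\subset\cD\rtimes\Gamma$ equals $(\cM\cap\cD)\rtimes\Gamma$.
\end{proposition}
\begin{proof}
For a finite set $F\subset\Gamma\setminus\{e\}$, the set $\{t\mid F^t\cap F\neq\emptyset\}$ is a finite union of cosets of subgroups of infinite index. By Neumann's lemma \cite{Ne54}, it is not all of $\Gamma$. Hence there is a sequence $(t_n)$ such that $h^{t_n}\to\infty$ and $h^{t_n^{-1}}\to\infty$ for every $h\neq e$. In particular, $t_n\to\infty$. We claim that
\begin{equation}\label{eq:mixlimit}
\lim_n\tau\big(x_1^{t_n}\,x_2\,x_3^{t_n}\,x_4\big)=\tau\big(\E(x_1)\E(x_3)\big)\,\tau\big(\E(x_2)\E(x_4)\big)
\end{equation}
for all $x_1,\dots,x_4\in\cD\rtimes\Gamma$ orthogonal to $L(\Gamma)$.

As in Lemma~\ref{lem:moments}, we may assume that $x_i=b_iu_{h_i}$ with $\tau(b_i)=0$. If all $h_i$ are trivial, the claim is \eqref{eq:cl2}. Otherwise, the right side of \eqref{eq:mixlimit} is zero. We have
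\[
\tau(x_1^tx_2x_3^tx_4)=\tau\big(x_2^{t^{-1}}x_3\,x_4^{t^{-1}}x_1\big),
\]
and $(t_n^{-1})$ has the same properties as $(t_n)$. So we may assume that $h_1\neq e$. The trace $\tau(x_1^tx_2x_3^tx_4)$ vanishes unless $h_1^th_2h_3^th_4=e$, in which case it equals
\[
\tau\Big(\sigma_t(b_1)\;\sigma_{h_1^t}(b_2)\;\sigma_{h_4^{-1}th_3^{-1}}(b_3)\;\sigma_{h_4^{-1}}(b_4)\Big).
\]
Along $t=t_n$, the first three translations tend to infinity. Thus \eqref{eq:cl1} proves the claim.

Let $v\in\cD\rtimes\Gamma$ be self-adjoint with $\E(v)=0$, and put
\[
a=\E(\E_\cM(v)),\qquad x=\E_\cM(v)-\E_{L(\Gamma)}(v),\qquad w=\E_\cM(v)-v.
\]
Then $x\in\cM$, and $w$ is orthogonal to $\cM$. Both are orthogonal to $L(\Gamma)$, and $\E(x)=\E(w)=a$. By \eqref{eq:mixlimit},
\[
0=\lim_n\tau\big(x^{t_n}\,x\,x^{t_n}\,w\big)=\tau(a^2)^2.
\]
So $\E\circ\E_\cM$ vanishes on the kernel of $\E$. Taking adjoints in $L^2$ gives $\E_\cM(\cD)\subset\cD$, as required.
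\end{proof}

\subsection{Obstructions}
The first construction below is a variant of one in \cite[Section~3]{BH23}.

\begin{proposition}\label{prop:obstruction}
Let $\Gamma$ be an infinite group.
\begin{itemize}
\item[(i)] If $\Gamma$ is not ICC and $\cD$ is a Bernoulli shift as in Theorem~\ref{thm:bernoulli}, then there is a von Neumann algebra $L(\Gamma)\subset\cM\subset\cD\rtimes\Gamma$ with $\E(\cM)\not\subset\cM$.
\item[(ii)] If $\Gamma$ has a normal subgroup $K$ such that $L(K)$ is not a factor, then some free ergodic pmp action of $\Gamma$ fails the IVAP.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Let $p=\sum_t\alpha_tu_t$ be a central projection of $L(\Gamma)$ other than $0$ and $1$. Put
\[
\cM=p(\cD\rtimes\Gamma)p+(1-p)L(\Gamma).
\]
If $b\in\cM\cap\cD$, then $(1-p)b\in L(\Gamma)$. So $\tau(1-p)b=\E((1-p)b)$ is a scalar, and $\cM\cap\cD=\C$. Now take a non-zero element $b$ of trace zero in the copy of $\cD_0$ indexed by $e$. Its translates are pairwise orthogonal, so $\E(pbp)=\sum_t|\alpha_t|^2\,b^t$ is not a scalar. Hence it does not belong to $\cM$, although $pbp$ does.

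(ii) If $\Gamma$ is not ICC, apply (i) to the shift on $[0,1]^\Gamma$. Assume that $\Gamma$ is ICC. Its finite index subgroups are then ICC, so $\Lambda=\Gamma/K$ is infinite. Let $\Gamma$ act through $\Lambda$ on $X=\{\pm1\}^\Lambda$, with the uniform product measure and coordinate functions $r_s$, $s\in\Lambda$. This action is ergodic.

Choose a projection $p\neq0,1$ in the center of $L(K)$. The conjugate $p^t$ depends only on the coset $s=tK$, and we denote it by $p_s$. All the $p_s$ and $r_s$ commute with each other. Let $\cM$ be generated by $L(\Gamma)$ and $pr_e$. Conjugation by $\Gamma$ permutes the elements $p_sr_s$, and $(p_sr_s)^2=p_s\in L(\Gamma)$. So $\cM$ is the weakly closed linear span of the elements
\[
m=\Big(\prod_{s\in F}p_sr_s\Big)z,\qquad F\subset\Lambda\text{ finite},\quad z\in L(\Gamma).
\]
For such an element,
\[
\tau\big((1-p)r_e\,m\big)=\tau\Big(r_e\prod_{s\in F}r_s\Big)\;\tau\Big((1-p)\Big(\prod_{s\in F}p_s\Big)z\Big)=0,
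\]
since the first factor vanishes if $F\neq\{e\}$ and the second vanishes if $F=\{e\}$. Thus $(1-p)r_e$ is orthogonal to $\cM$. It is not orthogonal to $\E(pr_e)=\tau(p)r_e$. Hence $\E(\cM)\not\subset\cM$. Finally, regard $\cM$ as a subalgebra of $L^\infty(X\times[0,1]^\Gamma)\rtimes\Gamma$, where the action is free and ergodic.
\end{proof}

\subsection{Proof of the results stated in the introduction}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (i). Then no direct factor of $\Gamma$ has a non-trivial finite or abelian normal subgroup. In particular, the acylindrically hyperbolic factors are MIF by \cite{HO16}. So $\Gamma$ is verbally semisimple by Proposition~\ref{prop:examples}, and Theorem~\ref{thm:general} gives (iii).

If $\cN$ is a factor, the Ge--Kadison splitting theorem \cite{GK96} says that every von Neumann algebra between $\cN$ and $L^\infty(X)\ovt\cN$ has the form $\mathcal A\ovt\cN$ with $\mathcal A\subset L^\infty(X)$. For $\cM_0=\cM\cap(L^\infty(X)\ovt\cN)$, the algebra $\mathcal A$ is $\Gamma$-invariant. Hence $\mathcal A=L^\infty(Y)$ for a factor $Y$ of the action. This proves the last assertion. Taking $\cN=\C$ shows that (iii) implies (ii).

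If $K$ is a non-trivial finite or abelian group, then $L(K)$ is not a factor. So (ii) implies (i) by Proposition~\ref{prop:obstruction}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bernoulli}]
Combine Propositions~\ref{prop:mixing} and~\ref{prop:obstruction}(i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hom}]
Give each half of $Y\sqcup X$ mass $1/2$. The graph of $\theta$ is a von Neumann subalgebra of
\[
(L^\infty(Y)\rtimes\Gamma)\oplus(L^\infty(X)\rtimes\Gamma)=L^\infty(Y\sqcup X)\rtimes\Gamma,
\]
and it contains the canonical copy of $L(\Gamma)$. By Theorem~\ref{thm:general}, it is invariant under $\E\oplus\E$. This says that $\theta\circ\E=\E\circ\theta$, and the corollary follows.
\end{proof}

We end with two examples that mark the limits of Theorem~\ref{thm:main}.

\begin{example}\label{ex:wreath}
Let $\Gamma=(\Z/2\Z)\wr F_2$, with abelian base group $K$. The centralizer of any $h\neq e$ has cyclic image in $F_2$, which is trivial when $h\in K$. So this centralizer is amenable. As $\Gamma$ is non-amenable, there is no conjugation-invariant mean on $\Gamma\setminus\{e\}$; that is, $\Gamma$ is ICC and not inner amenable. By Theorem~\ref{thm:bernoulli}, its Bernoulli shift has the IVAP. By Proposition~\ref{prop:obstruction}(ii), another of its free ergodic actions does not.
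\end{example}

\begin{example}
One cannot replace $L^\infty(X)$ in Theorem~\ref{thm:main} by an arbitrary tracial algebra, for any $\Gamma\neq\{e\}$. Write $L(\Gamma*\langle z\rangle)=L(K)\rtimes\Gamma$, where $z$ has infinite order and $K$ is its normal closure. Choose a unitary $w\in L(\Gamma)$ that is not a scalar multiple of any $u_t$. Since $u_zw$ is a Haar unitary free from $L(\Gamma)$, there is an automorphism $\theta$ that fixes $L(\Gamma)$ pointwise and sends $u_z$ to $u_zw$.

The intermediate algebra $\cM=\theta(L(\Gamma*\langle z^2\rangle))$ contains $u_zwu_z$. If it were a crossed product, it would contain $u_zu_tu_z$ for every $t$ in the Fourier support of $w$. Applying $\theta^{-1}$ would give $u_z(w^*u_t)u_z\in L(\Gamma*\langle z^2\rangle)$. But $zsz\notin\Gamma*\langle z^2\rangle$ for $s\in\Gamma\setminus\{e\}$. So $w^*u_t$ would be a scalar, contrary to the choice of $w$.
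\end{example}

\end{document}
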